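\documentclass{amsart}

\usepackage{amssymb}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{TheoA}{Theorem A}
\newtheorem*{TheoB}{Theorem B}
\newtheorem*{TheoC}{Theorem C}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Complex hypercontractivity for spin systems]{Weissler's conjecture and complex hypercontractivity for spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We complete the proof of Weissler's 1979 conjecture, which describes the complex parameters for which the noise operator on the Hamming cube is a contraction from $L_p$ to $L_q$. The missing cases were $2<p<q<3$ and $\frac32<p<q<2$. When $p$ and $q$ lie on the same side of $2$, we prove the same characterization for Clifford algebras and their free products, mixed spin algebras, deformed Gaussian algebras and free groups. This restriction cannot be dropped, since Beckner's inequality for imaginary parameters fails in a spin algebra with six generators. Our main tool is a complex two-point inequality for operators, obtained by writing a Bernoulli variable as a normalized sum of many anticommuting ones.
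\end{abstract}

\maketitle

\section*{{\bf Introduction}}

Equip $\{-1,1\}^n$ with the uniform probability measure and write $x_A=\prod_{j\in A}x_j$ for the Walsh functions. The noise operator with parameter $z\in\C$ is given by $T_zx_A=z^{|A|}x_A$. Let $1<p\le q<\infty$. For real $z$, the theorem of Bonami and Gross \cite{Bonami,Gross} says that $T_z:L_p\to L_q$ is a contraction precisely when $z^2\le\frac{p-1}{q-1}$. Beckner \cite{Beckner} proved contractivity for $z=i\sqrt{p-1}$ and $q=p'$, and deduced the sharp Hausdorff-Young inequality from it. For general $z$, testing on functions close to a constant shows that $z$ must belong to
\[
\Omega_{p,q}=\Big\{z\in\C\,:\,\big|p-2-(q-2)z^2\big|\le p-q|z|^2\Big\}.
\]
Weissler \cite{W79} conjectured that this condition is also sufficient. He proved it outside the ranges
\[
2<p\le q<3\qquad\text{and}\qquad\tfrac32<p\le q<2.
\]
The Gaussian version of the conjecture, which is a consequence of the discrete one, was completed by Epperson \cite{Epperson}; see also \cite{Lieb,Janson}. On the cube, Ivanisvili and Nazarov \cite{IN} settled the case $p=q$ forty years after Weissler's paper. We refer to \cite{EI} for applications to approximation theory. As far as we know, the case $p<q$ has remained open in both ranges. Our first result closes this gap.

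\begin{TheoA}
Given $1<p\le q<\infty$ and $z\in\C$, the following are equivalent\,$:$
\begin{enumerate}
\item[i)] The norms of $T_z:L_p(\{-1,1\}^n)\to L_q(\{-1,1\}^n)$ are bounded in $n$.
\item[ii)] These norms equal $1$ for every $n$.
\item[iii)] $z\in\Omega_{p,q}$.
\end{enumerate}
\end{TheoA}

For real parameters, hypercontractivity has a well developed noncommutative counterpart. Carlen and Lieb \cite{CL} found the optimal time for Clifford algebras, using the matrix convexity inequality of \cite{BCL}. Biane \cite{Biane} treated spin algebras with mixed commutation and anticommutation relations, as well as deformed Gaussian algebras. Junge, Palazuelos, Parcet, Perrin and Ricard \cite{JPPPR} obtained the optimal time for free products of Clifford algebras. After partial results in \cite{JPPPR,RX}, free groups were recently settled by Xie and Zhang \cite{XZ}; another proof is in \cite{Yao}. Less is known for complex parameters. Kriegler \cite{Kriegler} found sectors of $L_p$-contractivity for several noncommutative semigroups, and Kemp \cite{Kemp} studied holomorphic subalgebras, but we are not aware of any noncommutative form of Weissler's theorem.

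Each of the algebras above is graded by the length of words, and we let $T_z$ multiply the words of length $d$ by $z^d$. Precise definitions are given in Section \ref{s:prelim}. The new cases of Theorem A are contained in our main result.

\begin{TheoB}
Let $\M$ be any of the following\,$:$
\begin{enumerate}
\item[a)] a spin algebra with arbitrary commutation signs,
\item[b)] a reduced free product of Clifford algebras,
\item[c)] a deformed Gaussian algebra $\Gamma_\nu(\R^n)$ with $-1<\nu<1$,
\item[d)] the free group algebra $\mathcal L(\F_n)$.
\end{enumerate}
If $2\le p\le q<\infty$ or $1<p\le q\le2$, then
\[
\big\|T_z:L_p(\M)\to L_q(\M)\big\|=1\quad\Leftrightarrow\quad z\in\Omega_{p,q}.
\]
When $p=q$, the same holds with matrix coefficients.
\end{TheoB}

For real $z$, the optimal condition is the same for all spin algebras and all exponents. One might therefore expect Theorem B to extend to $p<2<q$, where the commutative result is classical. It does not.

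\begin{TheoC}
There is a spin algebra $\M$ with six generators such that, for every $1<p<2$, the point $\omega=i\sqrt{p-1}\in\Omega_{p,p'}$ satisfies
\[
\big\|T_\omega:L_p(\M)\to L_{p'}(\M)\big\|>1.
\]
\end{TheoC}

Our starting point is the device on which \cite{JPPPR} is built. If $c_1,\dots,c_m$ are Clifford generators, then $m^{-1/2}(c_1+\dots+c_m)$ is \emph{exactly} a symmetric Bernoulli variable, for every $m$. In \cite{JPPPR}, following Speicher \cite{Speicher} and Biane, such sums serve to approximate free products by spin systems, where a matrix inequality is applied one generator at a time. We apply the same splitting to the two-point space itself. In the Gaussian setting a second order condition is enough to prove complex hypercontractivity \cite{Janson}, because a Gaussian variable is a sum of many small increments. The anticommuting splitting gives a Bernoulli variable the same property, at the price of working with matrices. This leads to a short proof of the theorem of Ivanisvili and Nazarov, and to its extension to operators.

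A second idea is needed for $p<q$. We regard $z\in\Omega_{p,q}$ as an inclusion between two ellipses and join them by a pencil. Along the pencil, $T_z$ factors into a diagonal step followed by a flow in which the exponent increases. The flow is controlled by a complex form of Gross' logarithmic Sobolev inequality.

\section{{\bf Preliminaries}}\label{s:prelim}

In this section we rewrite Weissler's condition in terms of quadratic forms and describe the algebras in Theorem B. Every von Neumann algebra below carries a normal faithful tracial state $\tau$. We write $\|f\|_p^p=\tau|f|^p$, and $\|f\|$ for the operator norm.

\subsection{Weissler's region}

For $p>1$ and $w\in\C$, set
\[
Q_p(w)=(p-1)(\re w)^2+(\im w)^2=\tfrac12\big(p|w|^2+(p-2)\re w^2\big).
\]
A form $A|w|^2+\re(Bw^2)$ with $A\in\R$ and $B\in\C$ is nonnegative if and only if $|B|\le A$. Hence
\begin{equation}\label{e:forms}
z\in\Omega_{p,q}\quad\Leftrightarrow\quad Q_q(zw)\le Q_p(w)\ \text{ for all }w\in\C.
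\end{equation}
The Euclidean norms $Q_p^{1/2}$ and $Q_{p'}^{1/2}$ on $\C=\R^2$ are dual to each other, so that
\begin{equation}\label{e:dual}
z\in\Omega_{p,q}\quad\Leftrightarrow\quad\bar z\in\Omega_{q',p'}.
\end{equation}
Note also that $|z|\le1$ for $z\in\Omega_{p,p}$.

\subsection{Graded algebras}\label{s:graded}

By a \emph{grading} of $\M$ we mean a sequence of subspaces $\Pol_0=\C\1,\Pol_1,\Pol_2,\dots$ of $\M$, mutually orthogonal in $L_2(\M)$, whose span $\Pol$ is dense in $L_p(\M)$ for every $p<\infty$. We put $Nf=df$ and $T_zf=z^df$ for $f\in\Pol_d$. We also require that, for $0<\rho<1$, the $L_2$-extension of $T_\rho$ restricts to a completely positive map on $\M$. This map is then unital, trace preserving and self-adjoint on $L_2(\M)$. The grading is called \emph{hypercontractive} if
\begin{equation}\label{e:H}
\|T_{\sqrt{p-1}}\,f\|_2\le\|f\|_p\qquad\text{for }f\in\M\text{ and }1<p\le2.
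\end{equation}
By duality, this implies
\begin{equation}\label{e:moments}
\|f\|_p\le(p-1)^{d/2}\|f\|_2\qquad\text{for }f\in\Pol_d\text{ and }p\ge2.
\end{equation}
The algebras in Theorem B carry the following standard gradings. All of them are known to be hypercontractive.

\begin{enumerate}
\item[a)] A \emph{spin algebra} is generated by self-adjoint unitaries $x_1,\dots,x_n$ with $x_ix_j=\varepsilon_{ij}x_jx_i$ for $i\ne j$, where $\varepsilon_{ij}=\varepsilon_{ji}=\pm1$. The ordered products $x_A$ form an orthonormal basis, and $\Pol_d$ is spanned by those with $|A|=d$. For each $j$ there is a trace preserving automorphism which changes the sign of $x_j$ and fixes the other generators. The choice $\varepsilon\equiv1$ gives the Hamming cube, and $\varepsilon\equiv-1$ gives the Clifford algebra $\mathcal C(\R^n)$. Inequality \eqref{e:H} is proved in \cite{Biane}.

\item[b)] In $\mathcal C(\R^{d_1})*\dots*\mathcal C(\R^{d_n})$, denote by $x_i^\alpha$ the generators of the $\alpha$-th factor. The reduced words $x_{A_1}^{\alpha_1}\cdots x_{A_\ell}^{\alpha_\ell}$, with $A_j\ne\emptyset$ and $\alpha_j\ne\alpha_{j+1}$, are orthonormal. The space $\Pol_d$ is spanned by those with $\sum_j|A_j|=d$. Inequality \eqref{e:H} is \cite[Theorem B]{JPPPR}. When all $d_\alpha=1$ we get the group algebra of $\mathbb G_n=\Z_2*\dots*\Z_2$.

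\item[c)] In $\Gamma_\nu(\R^n)$, the space $\Pol_d$ consists of the Wick products $W(\xi)$ with $\xi\in(\C^n)^{\otimes d}$. We have $\|W(\xi)\|_2^2\le d!\,|\xi|^2$, where $|\xi|$ is the usual Hilbertian tensor norm. Each isometry $V:\R^n\to\R^{n'}$ induces a trace preserving $*$-homomorphism $W(\xi)\mapsto W(V^{\otimes d}\xi)$; see \cite{BKS}. Inequality \eqref{e:H} is proved in \cite{Biane}.

\item[d)] In $\mathcal L(\F_n)$, the space $\Pol_d$ is spanned by the $\lambda(g)$ with word length $|g|=d$. Complete positivity is due to Haagerup \cite{Haagerup}. Inequality \eqref{e:H} is proved in \cite{W80} for $n=1$ and in \cite{XZ} for $n\ge2$. We use \cite{XZ} only for part d) of Theorem B with $p<q$.
\end{enumerate}

In each case $\Pol_1$ contains a self-adjoint element $x$ with $\|x\|_2=1$. A Taylor expansion in the commutative algebra generated by $x$ gives
\begin{equation}\label{e:nec}
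\|\1+\delta wx\|_p=1+\tfrac12\delta^2Q_p(w)+O(\delta^3)\qquad\text{as }\delta\to0.
\end{equation}
By \eqref{e:forms}, the condition $z\in\Omega_{p,q}$ is therefore necessary for contractivity.

\section{{\bf The diagonal case}}\label{s:diag}

We now prove Theorem B for $p=q$. We first establish an infinitesimal inequality for operators. Then we split a Bernoulli variable to make it global, and finally we split the generators of $\M$ to transfer it to the algebras of Theorem B.

\subsection{The Hessian of the $L_p$-norm}

Fix $p>2$ and put $\Phi(a)=\|a\|_p^p$. Second derivatives of $\Phi$ are the basic tool in \cite{BCL,RX}. Hessian estimates closely related to part i) below appear in recent work on sharp Hausdorff-Young inequalities \cite{QX,WY}.

\begin{lemma}\label{l:hessian}
For $a,b\in\M$, the function $t\mapsto\Phi(a+tb)$ is of class $C^2$ on $\R$. Its second derivative $H(a;b)$ at $0$ has the following properties\,$:$
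\begin{enumerate}
\item[i)] $H(a;zb)\le H(a;b)$ for every $z\in\Omega_{p,p}$.
\item[ii)] Given $R,\eta>0$, there is $\delta=\delta(p,R,\eta)>0$, independent of $\M$, such that for $\|a\|\le R$ and $\|b\|\le\delta$
\[
\big|\Phi(a+b)+\Phi(a-b)-2\Phi(a)-H(a;b)\big|\le\eta\|b\|^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We work in $\mathbb M_2\otimes\M$ with its normalized trace, and set
\[
A=\begin{bmatrix}0&a\\a^*&0\end{bmatrix},\qquad
B=\begin{bmatrix}0&b\\b^*&0\end{bmatrix},\qquad
U=\begin{bmatrix}\1&0\\0&-\1\end{bmatrix}.
\]
Then $\Phi(a+tb)=\tau|A+tB|^p$. Left and right multiplication by $A$ are commuting self-adjoint operators on $L_2$. Let $\mu_b$ be their joint spectral measure at the vector $B$. If $E$ is the spectral measure of $A$, then $\mu_b(I\times J)=\|E(I)BE(J)\|_2^2$, and the total mass is at most $\|b\|^2$. For a polynomial $\varphi$, direct expansion gives
\begin{equation}\label{e:second}
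\frac{d^2}{dt^2}\Big|_{t=0}\tau\big(\varphi(A+tB)\big)=\iint\frac{\varphi'(u)-\varphi'(v)}{u-v}\,d\mu_b(u,v).
\end{equation}
The right hand side is bounded by $\|b\|^2$ times the supremum of $|\varphi''|$ on $[-\|a\|,\|a\|]$. By polynomial approximation on compact intervals, $t\mapsto\tau(\varphi(A+tB))$ is $C^2$ and \eqref{e:second} holds for every $\varphi\in C^2(\R)$. This applies to $\varphi(u)=|u|^p$.

To prove ii), write $|u|^p=\varphi_1(u)+\varphi_2(u)$, where $\varphi_1$ is a polynomial and $|\varphi_2''|\le\eta/4$ on $[-R-1,R+1]$. For $\|b\|\le1$, the contribution of $\varphi_2$ to the left hand side of ii) is at most $\frac\eta2\|b\|^2$. That of $\varphi_1$ is at most $C\|b\|^4$, where $C$ depends only on $\varphi_1$ and $R$. This gives ii).

Let us prove i). Denote by $D(u,v)\ge0$ the continuous kernel in \eqref{e:second} for $\varphi=|\cdot|^p$. If $u,v>0$ and $u/v=e^{2s}\ne1$, then
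\[
\frac{D(u,v)}{D(-u,v)}=\frac{\tanh((p-1)s)}{\tanh s}\in[1,p-1].
\]
Since $D(-u,-v)=D(u,v)$, we get $D(-u,v)\le(p-1)D(u,v)$ on all of $\R^2$. Replacing $b$ by $ib$ turns $B$ into $iUB$. As $UAU=-A$, we have $\mu_{ib}(I\times J)=\mu_b((-I)\times J)$. It follows that
\begin{equation}\label{e:ecc}
H(a;ib)\le(p-1)H(a;b)\qquad\text{for all }a,b\in\M.
\end{equation}
By \eqref{e:second}, $w\mapsto H(a;wb)$ is a nonnegative quadratic form on $\C=\R^2$. Let $\lambda_1\ge\lambda_2$ be its eigenvalues. Its eigenvectors differ by a factor $i$, so \eqref{e:ecc} gives $\lambda_1\le(p-1)\lambda_2$. Hence, for some unimodular $w_0$,
\[
H(a;wb)=\gamma\,Q_p(w_0w)+(\lambda_2-\gamma)|w|^2,\qquad\gamma=\frac{\lambda_1-\lambda_2}{p-2}\in[0,\lambda_2].
\]
If $z\in\Omega_{p,p}$, neither summand is larger at $w=z$ than at $w=1$.
\end{proof}

\subsection{A complex two-point inequality for operators}

The next result plays the role that the Ball-Carlen-Lieb inequality has for real parameters. For $\M=\C$, it contains the theorem of Ivanisvili and Nazarov \cite{IN}.

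\begin{theorem}\label{t:twopoint}
Let $1<p<\infty$ and $z\in\Omega_{p,p}$. Then
\begin{equation}\label{e:twopoint}
\|a+zb\|_p^p+\|a-zb\|_p^p\le\|a+b\|_p^p+\|a-b\|_p^p\qquad\text{for all }a,b\in\M.
\end{equation}
Moreover, if $\theta$ is a trace preserving automorphism of $\M$ with $\theta^2=\id$, then
\[
S_\theta=\frac{1+z}2\,\id+\frac{1-z}2\,\theta
\]
is a contraction on $L_p(\M)$.
\end{theorem}

\begin{proof}
The case $p=2$ is clear, so assume first that $p>2$. Let $c_1,\dots,c_m$ be the generators of $\mathcal C(\R^m)$. For $0\le k\le m$, consider the following element of $\M\otimes\mathcal C(\R^m)$:
\[
y_k=a\otimes\1+\frac1{\sqrt m}\,b\otimes\big(zc_1+\dots+zc_k+c_{k+1}+\dots+c_m\big).
\]
Since $m^{-1/2}\sum_jc_j$ is a self-adjoint unitary of trace zero, $2\Phi(y_0)$ is the right hand side of \eqref{e:twopoint} and $2\Phi(y_m)$ is the left hand side. Write
\[
y_{k-1}=a_k+b_k,\qquad y_k=a_k+zb_k,\qquad b_k=m^{-1/2}\,b\otimes c_k.
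\]
A sum of $j$ distinct generators has norm $\sqrt j$, and $|z|\le1$. Thus $\|a_k\|\le\|a\|+2\|b\|$ for all $k$ and $m$. The automorphism which changes the sign of $c_k$ fixes $a_k$, so $\Phi(a_k+wb_k)=\Phi(a_k-wb_k)$ for every $w\in\C$. Given $\eta>0$, Lemma \ref{l:hessian} shows that for all large $m$ and all $1\le k\le m$
\[
2\Phi(y_k)-2\Phi(y_{k-1})\le H(a_k;zb_k)-H(a_k;b_k)+\frac{2\eta\|b\|^2}m\le\frac{2\eta\|b\|^2}m.
\]
Summing over $k$ and letting $\eta\to0$, we obtain \eqref{e:twopoint}.

Given $f\in\M$, apply this to $a=\frac12(f+\theta f)$ and $b=\frac12(f-\theta f)$. Then $a+b=f$ and $a+zb=S_\theta f$, while $\theta(a+wb)=a-wb$ for every $w$. Hence $\|S_\theta f\|_p\le\|f\|_p$.

The adjoint of $S_\theta$ is the same operator with $\bar z$ in place of $z$. By \eqref{e:dual}, contractivity follows for $1<p<2$ too. Finally, taking for $\theta$ the flip of $\M\oplus\M$ gives \eqref{e:twopoint} for these exponents.
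\end{proof}

\subsection{Splitting the generators}

The approximation used below follows the pattern of \cite[Lemma 2.5]{JPPPR}: after each generator is split into $m$ pieces, the terms with a repeated index become negligible.

\begin{proposition}\label{p:diag}
Let $\M$ be one of the algebras in Theorem B, let $1<p<\infty$ and let $z\in\Omega_{p,p}$. Then $\id\otimes T_z$ is a contraction on $L_p(\mathbb M_\ell\otimes\M)$ for every $\ell\ge1$.
\end{proposition}

\begin{proof}
In case a) we have $T_z=S_{\theta_1}\cdots S_{\theta_n}$, where $\theta_j$ changes the sign of $x_j$. It suffices to apply Theorem \ref{t:twopoint} to the automorphisms $\id\otimes\theta_j$.

In cases b) and c), we construct for each $m$ a larger algebra $\M_m$ of the same kind, a trace preserving embedding $\pi_m:\M\to\M_m$, and commuting trace preserving involutive automorphisms $\theta_1,\dots,\theta_m$ of $\M_m$.

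In case b), let $\M_m=*_\alpha\,\mathcal C(\R^{d_\alpha m})$, with generators $x_i^\alpha(k)$ for $1\le k\le m$. Put
\[
\pi_m(x_i^\alpha)=\frac1{\sqrt m}\sum_{k=1}^mx_i^\alpha(k).
\]
These sums satisfy the Clifford relations for each $\alpha$, so $\pi_m$ is a free product of trace preserving embeddings. Let $\theta_k$ change the sign of $x_i^\alpha(k)$ for all $i$ and $\alpha$.

In case c), let $\M_m=\Gamma_\nu(\R^n\otimes\R^m)$. We let $\pi_m$ be induced by the isometry $h\mapsto m^{-1/2}\sum_kh\otimes e_k$, and $\theta_k$ by the reflection which is $-1$ exactly on $\R^n\otimes e_k$.

Let $f$ be a reduced word of length $d$ in case b), or the Wick product of a tensor product of $d$ unit vectors in case c). In both cases
\[
\pi_m(f)=m^{-d/2}\sum_{k_1,\dots,k_d=1}^mf(k_1,\dots,k_d),
\]
where $f(k_1,\dots,k_d)$ arises by attaching the index $k_j$ to the $j$-th letter. Write $\pi_m(f)=f_m'+f_m''$, where $f_m'$ collects the terms with pairwise distinct indices. Each such term changes sign under exactly $d$ of the $\theta_k$ and is fixed by the others. Thus $S_m=S_{\theta_1}\cdots S_{\theta_m}$ satisfies $S_mf_m'=z^df_m'$.

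The remainder $f_m''$ is homogeneous of degree $d$ and has at most $\binom d2m^{d-1}$ terms. They are orthonormal in case b), and they are Wick products of orthonormal tensors in case c). Hence $\|f_m''\|_2^2\le d!\binom d2/m$, and \eqref{e:moments} in $\M_m$ gives $\|f_m''\|_p\to0$. By Theorem \ref{t:twopoint}, $S_m$ is a contraction on $L_p(\M_m)$. Therefore
\[
\|S_m\pi_m(f)-\pi_m(T_zf)\|_p\le2\|f_m''\|_p\longrightarrow0.
\]
The map $\id\otimes S_m$ is also a contraction, by the same theorem. By linearity, every $F\in\mathbb M_\ell\otimes\Pol$ then satisfies
\[
\|(\id\otimes T_z)F\|_p=\lim_{m\to\infty}\|(\id\otimes S_m\pi_m)F\|_p\le\|F\|_p.
\]

In case d), let $g_j$ be the generators of $\F_n$ and let $x_1,\dots,x_{2n}$ be those of $\mathcal L(\mathbb G_{2n})$. By \cite[Lemma 3.3]{JPPPR}, the formula
\[
\pi(\lambda(g_j))=\begin{bmatrix}0&x_{2j-1}\\x_{2j}&0\end{bmatrix}
\]
defines a trace preserving embedding of $\mathcal L(\F_n)$ into $\mathbb M_2\otimes\mathcal L(\mathbb G_{2n})$. Every nonzero entry of $\pi(\lambda(g))$ is a reduced word of length $|g|$. Thus $\pi T_z=(\id\otimes T_z)\pi$, and the assertion follows from case b) with coefficients in $\mathbb M_{2\ell}$.
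\end{proof}

\section{{\bf The off-diagonal case}}\label{s:off}

Throughout this section, $\M$ is any algebra with a hypercontractive grading. We show that the diagonal estimates imply those with $2\le p<q$, and then prove Theorems A and B.

\subsection{A complex logarithmic Sobolev inequality}

Let $r>2$. We say that $(\zeta,\kappa)\in\C\times[0,\infty)$ is \emph{$r$-admissible} if
\begin{equation}\label{e:adm}
\Big|(r-2)\zeta-\frac\kappa2\Big|\le r\re\zeta-\frac\kappa2.
\end{equation}
This is the infinitesimal form of the condition $e^{-\zeta t}\in\Omega_{r,r+\kappa t}$. The following numerical lemma contains the Stroock-Varopoulos inequality, for real $\zeta$, and the inequality of Liskevich and Perelmuter \cite{LP}, for $\kappa=0$.

\begin{lemma}\label{l:scalar}
If $(\zeta,\kappa)$ is $r$-admissible and $s,t\ge0$, then
\[
(\re\zeta)(s^r+t^r)-\big|\zeta st^{r-1}+\bar\zeta s^{r-1}t\big|\ge\frac{2\kappa}{r^2}\big(s^{r/2}-t^{r/2}\big)^2.
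\]
\end{lemma}

\begin{proof}
By \eqref{e:adm} we have $\re\zeta\ge0$, and equality forces $\zeta=\kappa=0$. By homogeneity and continuity we may thus assume that $\re\zeta=1$, $s=e^{v/r}$ and $t=e^{-v/r}$ with $v\in\R$. Put
\[
\sigma=1-\frac2r,\qquad\gamma=1-\frac{2\kappa}{r^2},\qquad C=\cosh v-1.
\]
Squaring \eqref{e:adm} gives $\sigma^2|\zeta|^2\le\gamma$, and in particular $\sigma^2\le\gamma$. We have
\[
\big|\zeta e^{-\sigma v}+\bar\zeta e^{\sigma v}\big|^2=4\big(1+|\zeta|^2\sinh^2\sigma v\big).
\]
The inequality to be proved therefore reads $1+|\zeta|^2\sinh^2\sigma v\le(1+\gamma C)^2$. Comparing power series, we find $\cosh\sigma v\le1+\sigma^2C$. Hence
\[
|\zeta|^2\sinh^2\sigma v\le|\zeta|^2\sigma^2C(2+\sigma^2C)\le\gamma C(2+\gamma C),
\]
as required.
\end{proof}

For $h\ge0$, write $\Ent(h)=\tau(h\log h)-\tau(h)\log\tau(h)$. For $f\in\M$, write $J_r(f)=f|f|^{r-2}$.

\begin{proposition}\label{p:lsi}
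If $(\zeta,\kappa)$ is $r$-admissible and $f\in\Pol$, then
\[
\frac\kappa{r^2}\Ent(|f|^r)\le\re\Big(\zeta\,\tau\big((Nf)J_r(f)^*\big)\Big).
\]
\end{proposition}

\begin{proof}
Fix $\delta>0$. Put $P=T_{e^{-\delta}}$ and $\mathcal E(h)=\tau((h-Ph)h)$ for $h\ge0$. We claim that every $f\in\M$ satisfies
\begin{equation}\label{e:SV}
\re\Big(\zeta\,\tau\big((f-Pf)J_r(f)^*\big)\Big)\ge\frac\kappa{r^2}\Big(\mathcal E(|f|^{r/2})+\mathcal E(|f^*|^{r/2})\Big).
\end{equation}
Since $\M$ is finite, $f=u|f|$ for some unitary $u\in\M$. By norm approximation, we may assume that $|f|=\sum_is_ie_i$ for a finite partition of $\1$ into projections $e_i$. Set $e_i'=ue_iu^*$, so that $|f^*|=\sum_is_ie_i'$, and define
\[
m_{ij}=\tfrac12\Big(\tau\big(P(e_i)e_j\big)+\tau\big(P(e_i')e_j'\big)\Big),\qquad
n_{ij}=\tau\big(P(ue_i)(ue_j)^*\big).
\]
Then $m_{ij}=m_{ji}\ge0$, $\sum_jm_{ij}=\tau(e_i)$ and $n_{ji}=\overline{n_{ij}}$. For $|w|=1$, the matrices
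\[
X_i(w)=\begin{bmatrix}e_i'&w\,ue_i\\\bar w\,e_iu^*&e_i\end{bmatrix}
\]
are positive. As $P$ is completely positive, the product $(\id\otimes P)(X_i(w))\,X_j(1)$ has nonnegative trace. This says that $m_{ij}+\re(wn_{ij})\ge0$ for all unimodular $w$, so $|n_{ij}|\le m_{ij}$.

After symmetrizing in $i$ and $j$, the left hand side of \eqref{e:SV} becomes
\[
\frac12\sum_{i,j}\Big[(\re\zeta)\,m_{ij}(s_i^r+s_j^r)-\re\Big(n_{ij}\big(\zeta s_is_j^{r-1}+\bar\zeta s_i^{r-1}s_j\big)\Big)\Big].
\]
By Lemma \ref{l:scalar}, it is at least
\[
\frac\kappa{r^2}\sum_{i,j}m_{ij}\big(s_i^{r/2}-s_j^{r/2}\big)^2,
\]
which is the right hand side of \eqref{e:SV}. This proves the claim.

Now \eqref{e:H} gives, for $h\in\M$ positive and $\delta\to0$,
\[
\mathcal E(h)=\|h\|_2^2-\|T_{e^{-\delta/2}}h\|_2^2\ge\|h\|_2^2-\|h\|_{1+e^{-\delta}}^2=\frac\delta2\Ent(h^2)+o(\delta).
\]
If $f\in\Pol$, then $\delta^{-1}(f-Pf)\to Nf$ in norm. Since $\Ent(|f^*|^r)=\Ent(|f|^r)$, the result follows on dividing \eqref{e:SV} by $\delta$ and letting $\delta\to0$.
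\end{proof}

\subsection{A pencil of ellipses}

The next lemma factors a point of $\Omega_{p,q}$ into a point of $\Omega_{p,p}$ and a path with admissible velocity.

\begin{lemma}\label{l:path}
Let $2\le p<q<\infty$ and $0\ne z\in\Omega_{p,q}$. There exist $t_0\in[0,1)$ and smooth functions $r:(t_0,1]\to(2,\infty)$ and $\xi:(t_0,1]\to\C\setminus\{0\}$ such that\,$:$
\begin{enumerate}
\item[i)] $r(1)=q$ and $\xi(1)=z$.
\item[ii)] The pair $(-\xi'(t)/\xi(t),\,r'(t))$ is $r(t)$-admissible for every $t$.
\item[iii)] Along some sequence $t\downarrow t_0$, we have $r(t)\to p$ and $\xi(t)\to z_0\in\Omega_{p,p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\le t\le1$, consider the positive definite forms
\[
R_t(w)=(1-t)Q_p(w)+tQ_q(zw)=\tfrac12\big(A(t)|w|^2+\re(B(t)w^2)\big),
\]
where
\[
A(t)=(1-t)p+tq|z|^2,\qquad B(t)=(1-t)(p-2)+t(q-2)z^2.
\]
By \eqref{e:forms}, $R_t(w)$ is nonincreasing in $t$. The function $\rho=|B|/A$ is continuous with values in $[0,1)$, and
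\[
\rho(0)=1-\frac2p<1-\frac2q=\rho(1).
\]
Its sublevel sets are intervals, because $|B|-cA$ is convex for each $c\in\R$.

Let $t_0<1$ be the largest $t$ with $\rho(t)\le\rho(0)$. Then $\rho(t_0)=\rho(0)$, and $\rho>\rho(0)\ge0$ on $(t_0,1]$. For $t_0<s<t\le1$ we have $\rho(s)\le\max\{\rho(0),\rho(t)\}=\rho(t)$. So $\rho$ is nondecreasing on $(t_0,1]$. It is also smooth there, since $B$ does not vanish.

On this interval, put $r=2/(1-\rho)$ and let $\xi$ be the smooth square root of $B/(r-2)$ with $\xi(1)=z$. Then i) holds and $r'\ge0$. Moreover $(r-2)\xi^2=B$ and $r|\xi|^2=A$, which means that
\begin{equation}\label{e:pencil}
R_t(w)=Q_{r(t)}(\xi(t)w).
\end{equation}
Differentiate in $t$, and write $\zeta=-\xi'/\xi$, $\kappa=r'$ and $v=\xi w$. We obtain
\[
0\ge\frac d{dt}R_t(w)=-\Big(r\re\zeta-\frac\kappa2\Big)|v|^2-\re\Big[\Big((r-2)\zeta-\frac\kappa2\Big)v^2\Big]
\]
for all $v\in\C$. This is \eqref{e:adm}, so ii) holds.

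Finally, $r(t)\to p$ as $t\downarrow t_0$, and $\xi$ is bounded. If $z_0$ is a limit point of $\xi(t)$, then \eqref{e:pencil} gives $Q_p(z_0w)=R_{t_0}(w)\le Q_p(w)$ for all $w$. Thus $z_0\in\Omega_{p,p}$.
\end{proof}

\subsection{Hypercontractivity bounds}

We can now combine the two steps.

\begin{proof}[{\bf Proof of Theorem B}]
Necessity follows from \eqref{e:nec}, and the case $p=q$ is Proposition \ref{p:diag}. Since $T_z\1=\1$, it remains to prove that $\|T_zf\|_q\le\|f\|_p$ for $p<q$, $z\in\Omega_{p,q}$ and $0\ne f\in\Pol$. The adjoint of $T_z$ is $T_{\bar z}$, so by \eqref{e:dual} we may assume that $2\le p<q$. We may also assume that $z\ne0$, since $T_0f=\tau(f)\1$.

Take $r$ and $\xi$ from Lemma \ref{l:path} and set $f_t=T_{\xi(t)}f$. These elements are nonzero and stay in a finite dimensional subspace $V\subset\Pol$. They satisfy $\frac d{dt}f_t=-\zeta Nf_t$ with $\zeta=-\xi'/\xi$.

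The map $(g,r)\mapsto\tau|g|^r$ is $C^1$ on $V\times(2,\infty)$. Indeed, its derivative in $g$ along $b$ is $r\re\tau(bJ_r(g)^*)$, its derivative in $r$ is $\tau(|g|^r\log|g|)$, and both are continuous. Therefore, with $r=r(t)$,
\[
\frac d{dt}\log\|f_t\|_{r(t)}=\frac1{\|f_t\|_r^r}\Big[\frac{r'(t)}{r^2}\Ent(|f_t|^r)-\re\Big(\zeta\,\tau\big((Nf_t)J_r(f_t)^*\big)\Big)\Big].
\]
This is nonpositive by Lemma \ref{l:path} ii) and Proposition \ref{p:lsi}. Letting $t\downarrow t_0$ along the sequence in Lemma \ref{l:path} iii), and then using Proposition \ref{p:diag}, we conclude that
\[
\|T_zf\|_q\le\|T_{z_0}f\|_p\le\|f\|_p.\qedhere
\]
\end{proof}

\begin{proof}[{\bf Proof of Theorem A}]
Clearly ii) implies i). If $z\notin\Omega_{p,q}$, then \eqref{e:nec} provides a function $f$ of one variable with $\|T_zf\|_q>\|f\|_p$. Its tensor powers show that i) fails. It remains to prove that iii) implies ii). If $2\le p\le q$ or $p\le q\le2$, this is Theorem B for the spin algebra with commuting generators. If $p<2<q$, it is part of Weissler's theorem \cite{W79}.
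\end{proof}

\section{{\bf Exponents on opposite sides of 2}}

Fix $1<p<2$, and let $q=p'$ and $\omega=i\sqrt{p-1}$. Then $Q_q(\omega w)=Q_p(w)$ for every $w$. In particular $\omega\in\Omega_{p,q}$, and the deficit
\[
\Delta(f)=\log\|f\|_p-\log\|T_\omega f\|_q
\]
vanishes to second order along all first degree perturbations of $\1$. We compute its fourth order term for two anticommuting generators.

\begin{lemma}\label{l:fourth}
Let $x,y$ be anticommuting generators of a spin algebra. Write $(\alpha,\beta)\in\C^2$ as $a+ib$ with $a,b\in\R^2$, and put $h=|a|^2$, $k=|b|^2$ and $c=a\cdot b$. Then, as $(\alpha,\beta)\to0$,
\[
\Delta(\1+\alpha x+\beta y)=\frac{p(2-p)}{12}\Big((p-1)h^2+\frac{k^2}{p-1}+6c^2\Big)+O\big((h+k)^3\big).
\]
\end{lemma}

\begin{proof}
Represent $x$ and $y$ by Pauli matrices. The singular values of $g=\1+\alpha x+\beta y$ are $\sqrt D\,e^{\pm u}$, where
\[
D=|\det g|=|1-(h-k)-2ic|,\qquad D\cosh2u=\|g\|_2^2=1+h+k.
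\]
All identities below are modulo $O((h+k)^3)$. We have
\[
\log D=-(h-k)-\tfrac12(h-k)^2+2c^2,\qquad\log\cosh2u=2h-2hk-2c^2.
\]
From $\log\cosh v=v^2/2-v^4/12+O(v^6)$ we deduce that $u^2=h+\frac23h^2-hk-c^2$. For any exponent $r>1$, it follows that
\begin{align*}
\log\|g\|_r&=\tfrac12\log D+\tfrac1r\log\cosh ru\\
&=\frac{(r-1)h+k}2-\frac{(r-1)(r^2+r-3)}{12}h^2-\frac{k^2}4-\frac{r-1}2hk-\frac{r-2}2c^2.
\end{align*}
Applying $T_\omega$ replaces $(h,k,c)$ by $(p-1)(k,h,-c)$. Now take $r=p$ for $g$ and $r=q$ for $T_\omega g$, and subtract using $(p-1)(q-1)=1$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem C}]
Let $\M$ be the spin algebra with generators $x_1,x_2,x_3$, $y_1,y_2,y_3$, where the $x_i$ commute with each other, the $y_j$ commute with each other, and $x_iy_j=-y_jx_i$ for all $i,j$. Consider
\[
f=\prod_{i=1}^3(\1+\alpha_ix_i)+\prod_{j=1}^3(\1+\beta_jy_j)-\1.
\]
Near the origin, $\Delta(f)$ is a real analytic function of the six complex coefficients. It is even in each of them, because the sign changes of the generators are trace preserving automorphisms which commute with $T_\omega$. Hence each monomial of degree at most five in its Taylor series has even degree and involves at most two of the coefficients. These monomials can be computed by setting the other coefficients equal to zero.

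No monomial of this kind involves two different $\alpha_i$, since $\Delta$ is additive on products of functions of independent commuting variables. The same holds for the $\beta_j$. Up to terms of order six, we get
\[
\Delta(f)=\sum_{i,j=1}^3\Delta(\1+\alpha_ix_i+\beta_jy_j)-2\sum_{i=1}^3\Delta(\1+\alpha_ix_i)-2\sum_{j=1}^3\Delta(\1+\beta_jy_j).
\]
Choose $\alpha_i=\delta(1+\omega)$ and $\beta_j=\delta(1-\omega)$ with $\delta>0$. In the notation of Lemma \ref{l:fourth},
\[
(h,k,c)=
\begin{cases}
\delta^2\big(2,\,2(p-1),\,0\big)&\text{in the first sum},\\
\delta^2\big(1,\,p-1,\,\pm\sqrt{p-1}\big)&\text{in the other two}.
\end{cases}
\]
In both cases the lemma gives $K\delta^4+O(\delta^6)$, with $K=\frac23p(p-1)(2-p)>0$. Therefore
\[
\Delta(f)=(9-6-6)K\delta^4+O(\delta^6),
\]
which is negative for small $\delta$.
\end{proof}

\subsection*{Further comments}

For $p<2<q$, factoring through $L_2$ shows that $T_z:L_p(\M)\to L_q(\M)$ is a contraction on the disc $|z|^2\le\frac{p-1}{q-1}$, for all the algebras in Theorem B. The exact region then lies between this disc and $\Omega_{p,q}$. It equals $\Omega_{p,q}$ for the Hamming cube, and Theorem C shows that it can be smaller for other commutation signs. We have not determined it for Clifford algebras, deformed Gaussian algebras or free groups.

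\end{document}
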